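\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\Congest}{\textsf{CONGEST}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{\bf Exact Distributed Maximum Flow in Diameter Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized \Congest{} algorithm that computes an \emph{exact} maximum flow in a \emph{directed} unit-capacity graph in $O(D)+\tO(n^{74/75})$ rounds, on a network with $n$ nodes and diameter $D$. A maximum bipartite matching takes $O(D)+\tO(n^{44/45})$ rounds. All earlier bounds for these problems on general networks are at least linear in $n$ or multiply $D$ by a polynomial in $n$. Ours are sublinear whenever $D$ is, and they are optimal up to a constant factor once $D\ge n^{0.99}$. The result extends to capacities bounded by a small power of $n$. Some such restriction is necessary: with capacities up to $n^2$, we prove that $\Omega(D\sqrt{\log n})$ rounds are required at diameter $n^\delta$, for every constant $0<\delta<1$.

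Two ingredients may be useful elsewhere:
\begin{compactenum}[(i)]
\item An algorithm that finds $K$ arc-disjoint paths in $O(D)+\tO(K^2n^{14/15})$ rounds, with no dependence on $K$ in the diameter term.
\item A separator theorem for unions of shortest augmenting paths taken in different residual graphs.
\end{compactenum}
\end{abstract}

\section{Introduction}

Ghaffari, Karrenbauer, Kuhn, Lenzen and Patt-Shamir~\cite{GKKLP} showed that a network can approximate an undirected maximum flow within a factor $1+\varepsilon$ in $(D+\sqrt n)\,n^{o(1)}\varepsilon^{-3}$ rounds. So information has to cross the network only $n^{o(1)}$ times. Nothing of this kind was known for exact or directed flows, even with unit capacities, and even for bipartite matching. Augmenting paths, gradient descent and interior point methods all perform polynomially many global steps in sequence, and every such step costs $D$ rounds. We show that a constant number of global steps is enough.

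\begin{theorem}\label{thm:main}
In the \Congest{} model, with high probability:
\begin{compactenum}[(a)]
\item A maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a directed graph with integer capacities at most $U\le n^{1/30}$ can be computed in $O(D)+\tO(U^{2/5}n^{74/75})$ rounds.
\item A maximum bipartite matching, or a maximum set of vertex-disjoint paths between two vertex sets, can be computed in $O(D)+\tO(n^{44/45})$ rounds, together with a minimum vertex cover or vertex cut.
\end{compactenum}
\end{theorem}

Maximum flow with capacities in $\{0,1\}$ needs $\Omega(D)$ rounds on \emph{every} network, because the flow leaving $s$ can depend on an arc at distance $D-1$. Hence, for unit capacities, Theorem~\ref{thm:main}(a) is optimal up to a constant factor on every network with $D\ge n^{0.99}$. Blikstad et al.~\cite{BJMY} reduce global vertex connectivity to minimum vertex cuts between two sets, with overhead $n^{o(1)}$. Part (b) therefore also computes vertex connectivity in $(D+n^{44/45})n^{o(1)}$ rounds.

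No bound of the form $O(D+n^{1-c})$ holds for all polynomial capacities.

\begin{theorem}\label{thm:lower}
For every constant $0<\delta<1$ and all large $n$, there is an $n$-node network of diameter $D=\Theta(n^\delta)$ on which computing the maximum flow value with probability $2/3$, for integer capacities at most $n^2$, takes $\Omega(D\sqrt{\log n})$ rounds.
\end{theorem}

These theorems do not determine the complexity of exact flow in full. Our exponents are far from the $\tilde\Omega(\sqrt n)$ lower bound for small diameters~\cite{DasSarma}, and we do not know whether arbitrary polynomial capacities can be handled in $\tO(D+n^{1-c})$ rounds.

\subsection{Model and Problem}

\paragraph{Model.}
The network is connected and has $n$ nodes with $O(\log n)$-bit identifiers. In each synchronous round, a link carries one \emph{word} of $O(\log n)$ bits in each direction. Nodes know $n$ and $U$ and have private random bits. Local computation is free, as usual, and our algorithm uses exponential local time. The notation $\tO$ hides polylogarithmic factors, and w.h.p.\ means with probability $1-n^{-c}$ for any fixed $c$. We often use that $M$ words can be gathered or broadcast on a tree of depth $h$ in $O(h+M)$ rounds.

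A directed graph is \emph{hosted} by the network if every node simulates $O(1)$ of its vertices and every arc joins vertices on equal or adjacent nodes. Both ends know the arc and its capacity. All graphs below are hosted and loopless. Communication along an arc is possible in both directions.

\paragraph{Problem.}
Besides ordinary arcs, we allow \emph{entries}, which have only a head, and \emph{exits}, which have only a tail. Both are called \emph{ports}. Capacities $c_e$ are nonnegative integers bounded by $\poly(n)$. A \emph{pseudoflow} is a vector $0\le f\le c$. We write $(Bf)_v$ for the inflow minus the outflow at $v$, ports included, and $\val(f)$ for the total flow on entries. A \emph{flow} is a pseudoflow with $Bf=0$, and $\OPT$ is the largest value of a flow. The $s$-$t$ problem has one entry at $s$ and one exit at $t$, both of large capacity. Each node must output the flow on its own arcs.

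\subsection{Related Work}

For exact flow with unit capacities, Forster et al.~\cite{FGLPSY} obtained $m^{3/7+o(1)}(\sqrt n D^{1/4}+D)$ rounds on graphs with $m$ arcs. De Vos~\cite{deVos} obtained $n^{1/2+o(1)}(\sqrt n+D)$ rounds for polynomial capacities and costs. Ahmadi, Kuhn and Oshman~\cite{AKO} compute a maximum bipartite matching in $O(n\log n)$ rounds, and Blikstad et al.~\cite{BBEMN} name the gap to the lower bound as a major open problem. By implementing a streaming algorithm of Assadi et al.~\cite{AJJST}, the authors of~\cite{BJMY} solve bipartite matching and vertex connectivity in sublinear time for $D\le n^{3/7-\Omega(1)}$. For small $D$ their algorithm is faster than ours, as is that of~\cite{FGLPSY} on sparse graphs. Jiang and Mukhopadhyay~\cite{JM} find $K$ vertex-disjoint paths in an undirected network in $\tO(K^3(D+\sqrt n))$ rounds.

We borrow several ideas. Representing disjoint paths by a random matrix is classical; see~\cite{CLL}, and Kratsch and Wahlstr\"om~\cite{KW} for its use in compressing a graph onto its terminals. Our sampling loop is in the spirit of Clarkson's algorithm~\cite{Clarkson}. Undirected graphs covered by few shortest paths are known to have small pathwidth~\cite{DFPT,BDGOP}. Closest to our separator lemma, Amiri~\cite{Amiri} uses distances as coordinates and cuts a family of directed shortest paths at a level that they cross rarely. Our lemma has to handle paths that are shortest in different residual graphs.

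The first-order method in Section~\ref{sec:local} uses Sherman's area-convex regularizer~\cite{Sherman,JST}; see~\cite{CR} for a recent local algorithm for approximate bipartite matching. The rounding step follows Cohen~\cite{Cohen} and Fischer~\cite{Fischer}. The lower bound combines geometric induced matchings, as in~\cite{AMS}, with geometrically decreasing weights, which Assadi, Chen and Khanna~\cite{ACK} used to encode pointer chasing in minimum cuts.

\subsection{Organization}

Section~\ref{sec:overview} explains the approach. Sections~\ref{sec:link} and~\ref{sec:sep} prove two structural facts that do not refer to the distributed model. Sections~\ref{sec:tools} and~\ref{sec:learn} turn them into an algorithm for flows of small value. Section~\ref{sec:local} shows how to get close to a maximum flow without global communication, and Section~\ref{sec:top} assembles Theorem~\ref{thm:main}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}.

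\section{Overview and Key Ideas}\label{sec:overview}

A local computation of $n^{1-c}$ rounds brings us within $K=n^{O(c)}$ units of a maximum flow. The difficulty lies in the last $K$ units. Their augmenting paths are long, each depends on the previous ones, and finding them in turn costs $KD$ rounds. Our main technical result removes the factor $K$.

\begin{theorem}\label{thm:small}
Given a directed graph with integer capacities and an integer $1\le K\le n^{1/15}$, an integral flow of value $\min\{K,\OPT\}$ can be computed w.h.p.\ in $O(D)+\tO(K^2n^{14/15})$ rounds.
\end{theorem}

\paragraph{The Components.}
Starred items are adapted from earlier work.
\begin{compactenum}
\item[*] Splitting the network into clusters of radius $\tO(L)$ with $O(k)$ boundary vertices in total, where $k=n/L$, and running many shortest path computations at once (Section~\ref{sec:tools}).
\item Letting the leader of each cluster learn \emph{all} cuts of size below $K$ between boundary vertices (Section~\ref{sec:learn}).
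\item Describing a large union of augmenting paths to a leader in few words (Sections~\ref{sec:sep} and~\ref{sec:tools}).
\item Getting within $K$ units of the optimum locally (Sections~\ref{sec:local} and~\ref{sec:top}).
\end{compactenum}
Once every cluster is understood, one convergecast to a global leader and one broadcast finish the job.

\paragraph{1. Learning a Cluster in Few Phases.}
There are exponentially many questions of the form ``how many disjoint paths join these $K$ boundary vertices to those $K$?'' The leader keeps a lower bound and an upper bound for each. It samples questions on which the bounds differ, and the cluster answers each with an augmenting path or a cut. A dimension argument shows that the bounds can change only $O(k^2K^2)$ times. Asking one question at a time would still be useless, since a round trip to the leader costs $L$ rounds and $kL=n$. However, the same argument shows that a large batch of random questions makes progress on most of the others. As a result, $\tO(K)$ phases suffice.

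\paragraph{2. Describing the Paths.}
The lower bounds come from the union $H$ of all augmenting paths found so far. This graph can have $\Omega(n)$ branching vertices, so the leader cannot collect it. A union of a few arbitrary paths can even be an expander. We show that a union of few \emph{shortest} augmenting paths falls into small connected pieces after the deletion of few arcs. Each piece collects itself along its own arcs and sends a small matrix to the leader.

\paragraph{3. The Local Stage.}
Since $K$ has to be a small power of $n$, we need relative error $n^{-1+O(c)}$ in sublinear time, and we cannot afford a global aggregation in each iteration. We use a proximal point method without normalization. After $\tO(T)$ rounds, its error against any flow is about $1/T$ times the total length of that flow.

\section{Linkages and Transfer Matrices}\label{sec:link}

In Sections~\ref{sec:link}--\ref{sec:learn}, graphs are multigraphs in which all arcs and ports have capacity one. For a set $X$ of entries and a set $Y$ of exits, let $\lambda_G(X,Y)$ be the maximum number of arc-disjoint paths that start with a port in $X$ and end with a port in $Y$. The pair $(X,Y)$ is \emph{linked} if $\lambda_G(X,Y)=|X|=|Y|$.

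Let $E$ consist of all arcs and ports. Define the $E\times E$ matrix $A$ by letting $A_{e,e'}$ be a separate indeterminate if the head of $e$ is the tail of $e'$, and $0$ otherwise. The \emph{transfer matrix} $M$ is the submatrix of $(I-A)^{-1}$ whose rows are the entries and whose columns are the exits. The next lemma is well known.

\begin{lemma}\label{lem:minor}
Over any field, if $|X|=|Y|$, then $\det(I-A)\det M[X,Y]$ is a polynomial of degree at most $|E|$. It is nonzero if and only if $(X,Y)$ is linked.
\end{lemma}
\begin{proof}
By Jacobi's identity, the expression equals $\pm\det (I-A)[E\setminus Y,E\setminus X]$. The nonzero terms of this determinant correspond to bijections $\pi:E\setminus Y\to E\setminus X$ that map each arc to itself or to an arc leaving its head. Different bijections give different monomials, so nothing cancels. Following $\pi$ from the elements of $X$ gives disjoint trails ending in $Y$, and these contain disjoint paths. Conversely, disjoint paths define such a bijection, which fixes all unused arcs.
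\end{proof}

Although $\lambda_G$ has exponentially many values, it can change only a few times as arcs are added.

\begin{lemma}\label{lem:chain}
Let $G_0\subseteq G_1\subseteq\cdots$ be graphs with the same $p$ entries and the same $p$ exits. Then $\lambda_{G_j}\ne\lambda_{G_{j+1}}$ for at most $p^2$ indices $j$.
\end{lemma}
\begin{proof}
View the coefficients of the transfer matrix $M_j$ of $G_j$ as formal power series over $\mathbb Q$. Let $I_j$ be the ideal of polynomials in $p^2$ variables that vanish at $M_j$. Power series form an integral domain, so $I_j$ is prime. Setting to zero all indeterminates that involve arcs of $G_{j+1}\setminus G_j$ turns $M_{j+1}$ into $M_j$. Hence $I_{j+1}\subseteq I_j$.

If $\lambda_{G_j}\ne\lambda_{G_{j+1}}$, some pair is linked in $G_{j+1}$ but not in $G_j$. By Lemma~\ref{lem:minor}, its minor lies in $I_j\setminus I_{j+1}$. A polynomial ring in $p^2$ variables has Krull dimension $p^2$, so a chain of its prime ideals has at most $p^2$ strict inclusions.
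\end{proof}

\section{Separators for Shortest Augmenting Paths}\label{sec:sep}

Fix a graph $G$ with $\nu$ vertices and ignore its ports. For an arc set $f$, the residual graph $G_f$ is obtained by reversing the arcs of $f$.

\begin{definition}
A \emph{$K$-augmentation} is a triple $(f,y,W)$ such that
\begin{compactitem}
\item $f$ is a union of at most $K$ arc-disjoint simple paths of $G$;
\item $y:V(G)\to\{0,\dots,\nu\}$ satisfies $y(v)\le y(u)+1$ for every arc $(u,v)$ of $G_f$; and
\item $W$ is a path of $G_f$ along which $y$ increases by exactly one at each step.
\end{compactitem}
\end{definition}
In our application, $y$ is the distance in $G_f$ from a set of sources, with value $\nu$ at unreachable vertices, and $W$ is a shortest path from that set.

\begin{lemma}\label{lem:sep}
Let $(f_i,y_i,W_i)$, $1\le i\le P$, be $K$-augmentations. Let $H$ consist of the arcs of $G$ that some $W_i$ traverses forward. For an integer $R\ge1$, draw $\theta$ uniformly from $\{0,\dots,R-1\}$, and \emph{cut} an arc $(u,v)$ of $H$ if
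\[
\lfloor (y_i(u)+\theta)/R\rfloor\ne\lfloor (y_i(v)+\theta)/R\rfloor\quad\text{for some }i.
\]
The expected number of cut arcs is at most $27P^2K\nu/R$. After their removal, every weakly connected component of $H$ has at most $PR$ arcs.
\end{lemma}
\begin{proof}
On a component, $y_i$ takes at most $R$ values. So the component contains at most $R$ vertices of $W_i$, and fewer than $R$ of its arcs. This proves the second claim.

For an arc set $S$, put $\var_i(S)=\sum_{(u,v)\in S}|y_i(v)-y_i(u)|$. Along any path, the total rise and the total fall of $y_i$ differ by at most $\nu$. Hence the variation of the path is at most $\nu$ plus twice either of them. We apply this three times.
\begin{compactenum}
\item Along an arc of $f_i$, the function $y_i$ falls by at most one, because the reversed arc is in $G_{f_i}$. Thus $\var_i(f_i)\le3K\nu$.
\item Along an arc outside $f_i$, it rises by at most one. Its total rise along the paths of $f_j$ is therefore at most $K\nu+\var_i(f_i)\le4K\nu$. Thus $\var_i(f_j)\le9K\nu$.
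\item A step of $W_j$ goes forward outside $f_i$, forward in $f_i$, or backward in $f_j$. The rise along $W_j$ is therefore at most $\nu+\var_i(f_i)+\var_i(f_j)\le13K\nu$. Thus $\var_i(W_j)\le27K\nu$.
\end{compactenum}
Index $i$ cuts an arc $(u,v)$ with probability at most $|y_i(v)-y_i(u)|/R$. Summing over $i$ and over the arcs of all $W_j$ proves the first claim.
\end{proof}

\section{Clusters, Searches and Pieces}\label{sec:tools}

\begin{lemma}\label{lem:cluster}
For $1\le L=O(n)$, the nodes can be partitioned w.h.p.\ in $O(D)+\tO(L)$ rounds into clusters, each with a spanning tree of depth $\tO(L)$, so that $O(n/L)$ nodes have a neighbor in another cluster.
\end{lemma}
\begin{proof}
Clustering by exponential shifts~\cite{MPX} takes $O(L\log n)$ rounds and gives trees of depth $O(L\log n)$ w.h.p. Each node has a neighbor in another cluster with probability $O(1/L)$. Run it $O(\log n)$ times, count the boundary nodes of all runs in one pipelined convergecast, and keep the best run.
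\end{proof}

The next two lemmas take place in a subnetwork with a spanning tree of depth $h$. Its root is called the \emph{leader}. The first uses the skeleton technique of~\cite{UY,Nanongkai}.

\begin{lemma}\label{lem:bfs}
Let $1\le L=O(n)$ and $k=n/L$. Suppose we are given $N$ directed graphs on a common vertex set, each with a set of sources, and $O(k)$ terminal vertices. In $O(h)+\tO(L+Nk^2)$ rounds, w.h.p.\ every vertex learns its distance from the sources in every graph. In the same time, a shortest path to one reachable terminal of the leader's choice can be marked in each graph.
\end{lemma}
\begin{proof}
Let the \emph{hubs} be the terminals together with a random sample of rate $\Theta(\log n/L)$. There are $\tO(k)$ hubs. In every graph, run a breadth-first search of depth $L$ from the source set and from each hub. A search sends $O(1)$ messages per link. Algorithms of at most $L$ rounds that together send at most $c$ messages per link can be run jointly in $\tO(L+c)$ rounds~\cite{Ghaffari}, so the searches take $\tO(L+Nk)$ rounds. The hubs send the resulting $\tO(Nk^2)$ distances to the leader.

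Fix one shortest path to each reachable vertex in each graph. W.h.p.\ any $L$ consecutive vertices on these paths include a hub. So the leader can compute the exact distances of all hubs. After it broadcasts them, every vertex can compute its own. To mark a path, the leader broadcasts its sequence of hubs, and each leg is retraced along the parent pointers of the corresponding search.
\end{proof}

A \emph{query} is a pair $q=(X,Y)$ of at most $K$ entries and at most $K$ exits. If a set of \emph{cut arcs} of a graph is given, the \emph{pieces} are the weakly connected components that remain after removing them, isolated vertices included.

\begin{lemma}\label{lem:pieces}
Let $H$ have at most $\beta\le\poly(n)$ cut arcs and ports in total, and let each piece have at most $L\le\poly(n)$ arcs. In $O(h+L+K\beta^2)$ rounds, w.h.p.\ the leader learns $\lambda_H(q)$ for all queries $q$. Afterwards, for any $N$ queries of its choice, acyclic integral maximum flows in $H$ can be computed in $O(h+N\beta)$ rounds.
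\end{lemma}
\begin{proof}
Regard a cut arc as an exit of the piece containing its tail and as an entry of the piece containing its head. Every vertex learns its whole piece, with ports, by communicating along the arcs of that piece. Pieces are vertex-disjoint, so this takes $O(L+\beta)$ rounds. One vertex of each piece evaluates the piece's transfer matrix at a random point over a prime field of size $n^{\Theta(K)}$. It sends the result and the names of the ports to the leader. These are at most $\beta^2$ field elements in total, of $O(K)$ words each.

A \emph{plan} for $q=(X,Y)$ is a set $S$ of cut arcs and of ports from $X\cup Y$ such that, in every piece, the entries in $S$ and the exits in $S$ form a linked pair. Its value is $|S\cap X|$. Gluing linkages of the pieces turns a plan into a flow of the same value. Conversely, the cut arcs and ports used by an integral flow form a plan. Call a plan \emph{best} if it has maximum value and, subject to this, minimum size.

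The leader accepts a set $S$ if, in every piece, the corresponding submatrix is square and nonsingular. By Lemma~\ref{lem:minor}, every accepted set is a plan. Fix one best plan for each of the at most $(\beta+1)^{2K}$ queries. By the Schwartz--Zippel lemma and a union bound over queries and pieces, w.h.p.\ no $\det(I-A)$ vanishes and all these plans are accepted. Exhaustive search then gives the leader a best plan for every query.

To obtain the flows, the leader broadcasts the $N$ plans. For each plan, all vertices of a piece compute the same linkage with the fewest arcs, without further communication. The glued flow is acyclic, since deleting a cycle would give a smaller plan or a smaller linkage.
\end{proof}

\section{Distributed Construction of Flows of Small Value}\label{sec:learn}

We now prove Theorem~\ref{thm:small}. Throughout this section,
\[
\mu=n^{1/15},\qquad L=\lceil K\mu^{14}\rceil,\qquad k=n/L,\qquad\text{so that }\tfrac12\le k\le\mu/K .
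\]

First reduce to one source $s$ and one sink $t$. Add two copies of a BFS tree of the network with arcs of capacity $K$, one directed away from its root $s$ and one directed towards its root $t$. Attach each entry to the first tree and each exit to the second, at the node that hosts it. Then cap all capacities at $K$ and replace each arc by parallel unit arcs. None of this changes $\min\{K,\OPT\}$.

Apply Lemma~\ref{lem:cluster}. The \emph{terminals} are $s$, $t$ and the vertices hosted by nodes that have a neighbor in another cluster. There are $O(k)$ of them.

\subsection{Learning One Cluster}

Let $G$ be the graph induced by one cluster, and let $\nu$ be its number of vertices. Attach $K$ entries and $K$ exits to each of its terminals. This gives $p=O(\mu)$ entries and as many exits.

\begin{lemma}\label{lem:learn}
In $\tO(KL)$ rounds of communication inside the cluster, w.h.p.\ we can compute a subgraph $H$ with $\lambda_H(q)=\lambda_G(q)$ for every query $q$, together with $\tO(\mu^7\nu/n)$ cut arcs that leave pieces of at most $L$ arcs.
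\end{lemma}

\paragraph{The Algorithm.}
We maintain a subgraph $H$, which initially has all vertices and ports but no arcs, and an arc set $Z$, initially empty. Let $G^Z$ be obtained from $G$ by replacing every ordinary arc outside $Z$ by $K$ parallel copies. Then $\lambda_H\le\lambda_G\le\lambda_{G^Z}$. Put
\[
\gap(q)=\lambda_{G^Z}(q)-\lambda_H(q).
\]
The \emph{weight} of $q$ is $4^{\gap(q)}$ if $\gap(q)>0$, and $0$ otherwise. Let $N=\lceil\mu^2/K\rceil$. We run at most $J=\Theta(K\log^2n)$ phases, and we put $P=NJ=\tO(\mu^2)$. A phase consists of the following steps.
\begin{compactenum}
\item Split $H$ into pieces by Lemma~\ref{lem:sep}, with $R=\lfloor L/P\rfloor$ and the best of $O(\log n)$ random shifts. The leader learns $\lambda_H$ on all queries by Lemma~\ref{lem:pieces}.
\item The leader learns $Z$ and the reachability relation of $G-Z$ among the terminals and the ends of arcs in $Z$. This determines $\lambda_{G^Z}$ on all queries, because an arc with $K$ copies does not restrict $K$ simple paths. If all gaps are zero, stop.
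\item The leader draws queries $q_1,\dots,q_N$ independently, with probabilities proportional to their weights.
\item For all $q_j=(X,Y)$ in parallel, compute an acyclic maximum flow $f$ in $H$. Then compute the distances $y$ in $G_f$ from the heads of the unused entries of $X$.
\begin{compactenum}[(a)]
\item If the tail of an unused exit of $Y$ is reachable, take a shortest path $W$ to it and add the forward arcs of $W$ to $H$.
\item Otherwise, add to $Z$ all arcs of $G$ that leave the reachable set.
\end{compactenum}
\end{compactenum}
We call the arcs added for $q_j$ its \emph{answer}. In case (a), $(f,y,W)$ is a $K$-augmentation, so Step~1 applies in later phases. The answer makes $\lambda_H(q_j)$ larger than $\val(f)$. In case (b), the reachable set defines a cut of capacity $\val(f)$ between $X$ and $Y$. The answer has at most $K$ arcs and makes $\lambda_{G^Z}(q_j)$ equal to $\val(f)$.

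\begin{proof}[Proof of Lemma~\ref{lem:learn}]
When the algorithm stops, $\lambda_H=\lambda_G$ on all queries. It remains to bound the number of phases and their cost. The subroutines fail with total probability $n^{-c}$, so we may analyze the process in which any wrong output is replaced by a correct one.

\emph{Number of phases.}
Let $\Phi$ be the total weight. Initially $\Phi\le4^K(p+1)^{2K}=2^{O(K\log n)}$. Consider a phase, and fix all its random choices other than the samples. We break ties by identifiers, so the answer to $q_j$ does not depend on the other samples. For the analysis, insert the answers one at a time. Let $u_j$ be the probability that a fresh sample from the distribution of Step~3 has the same gap after $j$ insertions as at the start of the phase. Then $u_0\ge u_1\ge\dots\ge u_N$.

Given $q_1,\dots,q_{j-1}$, the gap of $q_j$ is still unchanged with probability $u_{j-1}$. In that case, inserting its answer changes $\lambda_H$ or $\lambda_{G^Z}$. Call the phase \emph{bad} if $u_N>1/4$. The expected number of changes in the phase is at least
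\[
\sum_{j=1}^N\mathbb E[u_{j-1}]\ \ge\ N\,\mathbb E[u_N]\ \ge\ \frac N4\Pr[\text{the phase is bad}].
\]
The graphs $H$ increase and the graphs $G^Z$ decrease. By Lemma~\ref{lem:chain}, there are at most $2p^2$ changes in the entire execution. So the expected number of bad phases is at most $8p^2/N=O(K)$.

When the gap of a query drops, its weight drops by a factor of at least $4$. A phase that is not bad therefore multiplies $\Phi$ by at most $u_N+1/4\le1/2$, and there are $O(K\log n)$ such phases. Thus, from any state, the expected number of remaining phases is $O(K\log n)$. Applying Markov's inequality to $O(\log n)$ consecutive blocks of phases shows that $J$ phases suffice w.h.p.

\emph{Cost of a phase.}
Vertices store their values $y$ from all phases and exchange them with their neighbors, which takes $O(P)$ rounds. Since $K/L\le\mu/n$, the best shift in Step~1 w.h.p.\ cuts
\[
O(P^3K\nu/L)=\tO(\mu^7\nu/n)
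\]
arcs, and pieces have at most $PR\le L$ arcs. So Lemma~\ref{lem:pieces} applies with $\beta=\tO(\mu^7)$ and takes $\tO(L+K\mu^{14})=\tO(L)$ rounds.

Step~2 concerns $O(k+KP)=\tO(\mu^3)$ vertices. We apply Lemma~\ref{lem:bfs} with each of them as a source and gather the results, in $\tO(L+\mu^6)$ rounds. Steps~3 and~4 take $\tO(L+N\beta+Nk^2)=\tO(L+\mu^9)$ rounds by Lemmas~\ref{lem:pieces} and~\ref{lem:bfs}. Hence a phase takes $\tO(L)$ rounds.
\end{proof}

\subsection{Combining the Clusters}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Apply Lemma~\ref{lem:learn} in all clusters $Q$ at once, obtaining subgraphs $H_Q\subseteq G_Q$. Let $H^*$ consist of the ordinary arcs of all $H_Q$ and all arcs between clusters. We claim that the maximum $s$-$t$ flow in $H^*$ is at least $\min\{K,\OPT\}$.

Let $S$ be the source side of an $s$-$t$ cut in $H^*$ with fewer than $K$ arcs, and let $\gamma_Q<K$ of these arcs lie in $H_Q$. Suppose $G_Q$ had $\gamma_Q+1$ disjoint paths from its terminals inside $S$ to its terminals outside $S$. Their endpoints would define a query $q$ with $\lambda_{G_Q}(q)>\gamma_Q\ge\lambda_{H_Q}(q)$, which is impossible. By Menger's theorem, $G_Q$ has a cut with at most $\gamma_Q$ arcs that splits the terminals as $S$ does. All arcs between clusters join terminals. So these cuts combine into an $s$-$t$ cut of the whole graph that is no larger than the given cut of $H^*$. This proves the claim.

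Attach $K$ entries to $s$ and $K$ exits to $t$. Keep the cut arcs of all clusters, and also cut the $O(k^2K)$ arcs between clusters. Since the cluster sizes sum to $O(n)$, there are $\tO(\mu^7)$ cut arcs and ports. Apply Lemma~\ref{lem:pieces} to $H^*$ on a BFS tree of the network, with the query that consists of all ports. This yields the required flow in $O(D)+\tO(L)$ rounds. The total is $O(D)+\tO(KL)=O(D)+\tO(K^2n^{14/15})$.
\end{proof}

\section{Local Computation of Nearly Optimal Pseudoflows}\label{sec:local}

We return to capacitated graphs. Assume there are $m\le\poly(n)$ arcs and ports, all of positive capacity, with $O(1)$ arcs between any two vertices. Given costs $g_e\in\{0,\pm\frac12\}$ and a polynomially bounded integer vector $b$, define
\[
\phi(x)=\langle g,x\rangle+\|Bx-b\|_1\qquad(0\le x\le c).
\]

\begin{lemma}\label{lem:local}
For $1\le T\le n$, in $\tO(T)$ rounds we can compute an integral pseudoflow $x$ such that w.h.p., for every pseudoflow $x^*$,
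\[
\phi(x)\le\phi(x^*)+\|x^*\|_1/T+O(\log n).
\]
\end{lemma}

Let $\ell=\Theta(\log n)$ and $\tau=\Theta(T\log n)$ be sufficiently large integers, and put $\phi_i(x)=\phi(x)+4i\|x\|_1/\tau$. We first minimize $\phi_\ell$ fractionally. Its extra term then pays for the rounding.

\subsection{The Proximal Point Method}

\begin{lemma}\label{lem:prox}
In $O(\tau\log n)$ rounds we can compute a pseudoflow $\bar x$ such that, for every pseudoflow $x^*$,
$\phi_\ell(\bar x)\le\phi_\ell(x^*)+O(\log n)(\|x^*\|_1+1)/\tau$.
\end{lemma}
\begin{proof}
Let $g'_e=g_e+4\ell/\tau$. For $z=(x,y)$ with $0\le x\le c$ and $y\in[-1,1]^V$, define
\[
\mathcal L(x,y)=\langle g',x\rangle+\langle y,Bx-b\rangle,\qquad F(z)=(g'+B^\top y,\ b-Bx).
\]
Then $\phi_\ell(x)=\max_y\mathcal L(x,y)$ and $\langle F(z),z-z^*\rangle=\mathcal L(x,y^*)-\mathcal L(x^*,y)$. The regularizer is
\[
r(x,y)=\sum_e x_e\Big(18\ln x_e+\sum_{v\in e}y_v^2\Big).
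\]
It is convex, because $9x\ln x+xy^2$ has a positive definite Hessian for $x>0$ and $|y|\le1$. So $\Delta(z^*,z)=r(z^*)-r(z)-\langle\nabla r(z),z^*-z\rangle$ is nonnegative.

\emph{One step.} From a point $z^\circ$ with $x^\circ>0$, we move to a point $z$ with $x>0$ that satisfies
\begin{equation}\label{eq:vi}
\langle F(z)+\nabla r(z)-\nabla r(z^\circ),\ z^*-z\rangle\ge-1/\tau\qquad\text{for all }z^*.
\end{equation}
To find it, let $a_v(x)=\sum_{e\ni v}x_e$ and define
\begin{align*}
\mathcal X(y)_e&=\min\Big\{c_e,\ x^\circ_e\exp\Big(-\tfrac1{18}\Big[g'_e+(B^\top y)_e+\sum_{v\in e}\big(y_v^2-(y^\circ_v)^2\big)\Big]\Big)\Big\},\\
\mathcal Y(x)_v&=\text{the point of $[-1,1]$ closest to }\ \frac{2a_v(x^\circ)y_v^\circ+(Bx-b)_v}{2a_v(x)} .
\end{align*}
If $x=\mathcal X(y)$, each arc contributes a nonnegative amount to the left side of~\eqref{eq:vi}. If $y=\mathcal Y(x)$, so does each vertex.

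In the maximum norm, $y\mapsto\ln\mathcal X(y)$ is $\frac13$-Lipschitz, since each of the at most two ends of an arc contributes $3/18$. Where the quotient in $\mathcal Y(x)_v$ lies in $[-1,1]$, its derivative with respect to $\ln x_e$, for $e\ni v$, has absolute value at most $3x_e/(2a_v(x))$. So $\ln x\mapsto\mathcal Y(x)$ is $\frac32$-Lipschitz, and $\mathcal Y\circ\mathcal X$ is a contraction with factor $\frac12$.

Iterate this map $O(\log n)$ times, rounding $y$ to multiples of $n^{-C}$ each time, and set $x=\mathcal X(y)$ for the final $y$. Then $\|y-\mathcal Y(x)\|_\infty=O(n^{-C})$. The contribution of a vertex to~\eqref{eq:vi} is a quadratic function of $y_v$ with polynomially bounded coefficients. Hence~\eqref{eq:vi} holds if the constant $C$ is large. An iteration takes $O(1)$ rounds: only the rounded values $y_v$ are sent, and both ends of $e$ compute $x_e$ from them.

\emph{Convergence.} We have $\langle\nabla r(z)-\nabla r(z^\circ),z^*-z\rangle=\Delta(z^*,z^\circ)-\Delta(z^*,z)-\Delta(z,z^\circ)$. So~\eqref{eq:vi} gives
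\[
\mathcal L(x,y^*)-\mathcal L(x^*,y)\le\Delta(z^*,z^\circ)-\Delta(z^*,z)+1/\tau .
\]
Start from $z_0$ with $x_e=1/m$ and $y=0$. Then
\[
\Delta(z^*,z_0)\le18\sum_e\big(x^*_e\ln(mx^*_e)-x_e^*+1/m\big)+2\|x^*\|_1=O(\log n)(\|x^*\|_1+1).
\]
Take $\tau$ steps and let $(\bar x,\bar y)$ be the average of the resulting points. Summing the inequalities bounds $\mathcal L(\bar x,y^*)-\mathcal L(x^*,\bar y)$ by $O(\log n)(\|x^*\|_1+1)/\tau$. Finally choose $y^*=\sgn(B\bar x-b)$ and use $\mathcal L(x^*,\bar y)\le\phi_\ell(x^*)$.
\end{proof}

\subsection{Rounding}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Round $\bar x$ down to multiples of $2^{-\ell}$. This changes $\phi_\ell$ by at most $1$. For $i=\ell,\dots,1$, we turn a pseudoflow $x$ whose values are multiples of $2^{-i}$ into a pseudoflow $x'$ whose values are multiples of $2^{1-i}$.

Call an arc or port \emph{odd} if $2^ix_e$ is odd. At most $2^i\|x\|_1$ are odd. Each vertex pairs up its odd arcs and ports, leaving at most one over. It then dissolves each pair independently with probability $1/\tau$. The remaining pairs chain the odd arcs into open and closed trails. W.h.p.\ every trail has length $O(\tau\log n)$, and at most $2^{i+1}\|x\|_1/\tau+O(\log n)$ pairs are dissolved. Each trail chooses a direction, adds $2^{-i}$ on its forward arcs and subtracts $2^{-i}$ on its backward arcs. The result $x'$ respects the capacities.

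Consider the change of $\phi_{i-1}$. An intact pair does not affect $Bx$. If a vertex $v$ has a leftover arc, then $(Bx-b)_v$ is an odd multiple of $2^{-i}$. So a change $\eta=\pm2^{-i}$ caused by that arc changes $|(Bx-b)_v|$ by exactly $\eta\sgn(Bx-b)_v$. Each dissolved pair adds at most $2^{1-i}$ on top of this. Apart from the dissolved pairs, the change of $\phi_{i-1}$ is therefore a sum with one term per trail, and reversing a trail negates its term. Each trail computes its term in $\tO(\tau)$ rounds and chooses the direction that makes it nonpositive. Hence
\[
\phi_{i-1}(x')\le\phi_{i-1}(x)+4\|x\|_1/\tau+O(2^{-i}\log n)=\phi_i(x)+O(2^{-i}\log n).
\]
The final pseudoflow is integral, and its value of $\phi=\phi_0$ is at most $\phi_\ell(\bar x)+O(\log n)$. Lemma~\ref{lem:prox} and the choice of $\tau$ complete the proof.
\end{proof}

\section{The Complete Algorithm}\label{sec:top}

For a pseudoflow $f$, let $\imb(f)=\|Bf\|_1$, and define its \emph{defect} as
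\[
\kappa(f)=\tfrac12(\OPT-\val(f))+\imb(f).
\]
Summing $Bf$ over the source side of a minimum cut gives $\val(f)\le\OPT+\imb(f)$. Consequently,
\begin{equation}\label{eq:defect}
\imb(f)\le2\kappa(f)\qquad\text{and}\qquad|\OPT-\val(f)|\le2\kappa(f).
\end{equation}

\subsection{Reducing the Defect}

The residual graph of an integral pseudoflow $f$ has, for each arc or port $e$, a forward copy of capacity $c_e-f_e$ and a reversed copy of capacity $f_e$. Copies of capacity zero are dropped. A pseudoflow $x$ in it defines a new pseudoflow $f\oplus x$. Give cost $-\frac12$ to the forward copies of entries, $+\frac12$ to their reversed copies and $0$ to everything else, and let $b=-Bf$. Then $\phi(x)$ and $\kappa(f\oplus x)$ differ by a constant. So Lemma~\ref{lem:local} gives the following.

\begin{corollary}\label{cor:defect}
In $\tO(T)$ rounds, w.h.p.\ we can replace $f$ by an integral pseudoflow of defect at most $\|x^*\|_1/T+O(\log n)$, for any $x^*$ such that $f\oplus x^*$ is a maximum flow.
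\end{corollary}

The layering argument of Even and Tarjan~\cite{ET} supplies a short $x^*$.

\begin{lemma}\label{lem:volume}
In an $s$-$t$ instance with arc capacities at most $U$, let $f$ be an integral pseudoflow of defect $\kappa$. There is an $x^*$ such that $f\oplus x^*$ is a maximum flow and $\|x^*\|_1=O(n\sqrt{U\kappa}+\kappa)$.
\end{lemma}
\begin{proof}
Let $f^*$ be an integral maximum flow. By~\eqref{eq:defect}, it differs from $f$ by $O(\kappa)$ on the two ports. On the ordinary arcs, $f^*-f$ ships $O(\kappa)$ units between certain integer supplies and demands in the residual graph. Any other way of shipping them gives a maximum flow as well.

Ship them one unit at a time along shortest augmenting paths. Suppose that $j$ units remain and that the remaining supplies are at distance $d\ge1$ from the remaining demands. Among the breadth-first layers $0,\dots,d$, some two consecutive layers have $O(n/d)$ vertices. All $j$ units must pass directly from the first of these layers to the second, so $j=O(Un^2/d^2)$. Thus $d=O(n\sqrt{U/j})$, and we sum over $j$.
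\end{proof}

\subsection{Finishing the Flow}

\begin{lemma}\label{lem:finish}
Given an integral pseudoflow $f$ and an integer $K$ with $4\kappa(f)\le K\le n^{1/15}$, a maximum flow and a minimum cut can be computed w.h.p.\ in $O(D)+\tO(K^2n^{14/15})$ rounds.
\end{lemma}
\begin{proof}
The pseudoflow decomposes into cycles and paths. Each path starts at an entry or a vertex with a deficit, and ends at an exit or a vertex with a surplus. Hence all surplus can be sent back to entries and deficits along the reversed arcs of $f$. This is a maximum flow problem of value at most $\imb(f)\le K$, and we solve it by Theorem~\ref{thm:small}. Afterwards all paths end at exits, so a second application cancels the remaining deficits against exits.

We now have a flow of value at least $\val(f)-\imb(f)$, which is at least $\OPT-K$ by~\eqref{eq:defect}. A third application, in the residual graph, makes it maximum. The vertices reachable from unsaturated entries in the final residual graph form a minimum cut. Lemma~\ref{lem:bfs} with $L=\lceil n^{2/3}\rceil$ finds them in $O(D)+\tO(n^{2/3})$ rounds.
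\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Let $T=U^{2/5}n^{74/75}\le n$. By Corollary~\ref{cor:defect} and Lemma~\ref{lem:volume}, in $\tO(T)$ rounds a defect $\kappa$ is reduced to
\[
O\big((n\sqrt{U\kappa}+\kappa)/T+\log n\big)\le\kappa/2+O(Un^2/T^2+\log n).
\]
Start from $f=0$ and repeat this $O(\log n)$ times. The defect is then $O(U^{1/5}n^{2/75})=O(n^{1/30})$. Lemma~\ref{lem:finish} takes $O(D)+\tO(U^{2/5}n^{4/75+14/15})=O(D)+\tO(T)$ rounds.

(b) Use the usual flow formulations with unit capacities, splitting vertices where necessary. They are hosted by the network, and they have a maximum flow $x^*$ with $\|x^*\|_1=O(n)$. One application of Corollary~\ref{cor:defect} to $f=0$, with $T=n^{44/45}$, gives defect $O(n^{1/45})$. Lemma~\ref{lem:finish} takes $O(D)+\tO(n^{2/45+14/15})=O(D)+\tO(T)$ rounds. To obtain a vertex cover or vertex cut, treat the original edges as uncapacitated in the final reachability computation.
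\end{proof}

\section{A Lower Bound for Large Capacities}\label{sec:lower}

We prove Theorem~\ref{thm:lower} by a reduction from \emph{pointer chasing}. Alice and Bob each hold a function on a set of size $N$. Starting from a fixed element, their functions are applied alternately, $r$ times in total, and they must output the parity of the result. Any randomized protocol with error $1/3$ and fewer than $r-1$ messages sends $\Omega(N/r)$ bits~\cite{MYZ}.

Let $\gamma=(1+\delta)/2$ and $d=\lfloor\sqrt{\log n}\rfloor$, and let $C=2^{\Theta(d)}$ be the largest even integer not exceeding $n^{\gamma/d}$. Pointers are elements of $[C]^d$, so $N=C^d=\Theta(n^\gamma)$. The parity of a pointer is that of its first coordinate. By the pigeonhole principle, there is an integer $\rho\le dC^2$ for which $\Sigma=\{w\in[C]^d:\|w\|^2=\rho\}$ has size $\sigma\ge N/(dC^2)$. Let $X$ be the set of integer points of norm at most $2\sqrt d\,C$. It contains all integer points within distance $\sqrt\rho$ of a pointer, and comparing volumes gives $|X|\le2^{O(d)}N$.

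\paragraph{A Table Lookup.}
Encode a pointer $z$ by Boolean variables $u_{i,a}$ that indicate $z_i=a$. For $x\in X$ and $S=9dC^2$, let
\[
\alpha_x(u)=\sum_{i,a}(x_i-a)^2u_{i,a},\qquad\alpha'_x(u)=dS-\sum_{i,a}\big(S-(x_i-a)^2\big)u_{i,a}.
\]
Both equal $\|x-z\|^2$ when $u$ encodes $z$. The first is nondecreasing in $u$ and the second is nonincreasing. Put $V=\sum_{w\in\mathbb Z^d}\max\{0,\rho+1-\|w\|^2\}$. For a table $\chi:[C]^d\to\{0,1\}$, introduce an output variable $o$, private variables $p_x,q_x$ for $x\in X$, all Boolean, and the function
\begin{align*}
\mathcal E={}&\sum_xp_x\big(\alpha'_x(u)-\rho-1\big)+\sum_x(1-q_x)\big(\alpha_x(u)-(\rho+1)(1-o)\big)\\
&+\sum_{z':\chi(z')=1}\ \sum_{w\in\Sigma}p_{z'+w}(1-q_{z'-w})-(V-\sigma/2)\,o .
\end{align*}
All its quadratic coefficients are nonpositive.

\begin{lemma}\label{lem:lookup}
If $u$ encodes $z$, then $\min_{p,q}\mathcal E$ is smaller by $\sigma/2$ for $o=\chi(z)$ than for $o\ne\chi(z)$.
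\end{lemma}
\begin{proof}
For $o=1$ it is best to set all $q_x=1$, and the minimum is $-2V+\sigma/2$. For $o=0$, each of the choices $p_x=1$ and $q_x=0$ earns $\rho+1-\|x-z\|^2$. We may assume that they are made only inside the ball $\|x-z\|^2\le\rho$. The squared distances of $z'+w$ and $z'-w$ from $z$ sum to $2\|z'-z\|^2+2\rho$, so both points lie in this ball only if $z'=z$. If $\chi(z)=1$, this leaves $\sigma$ disjoint pairs of variables. In each pair both choices earn $1$, and making both costs $1$. The minimum is therefore $-2V+\sigma\chi(z)$.
\end{proof}

\paragraph{Chasing the Pointers.}
Let $u^0$ be the constant encoding of the initial pointer. For $j=1,\dots,r$, let $\mathcal E_j$ be a sum of $dC$ lookups with input $u^{j-1}$, one for each output $u^j_{i,a}$. Their tables encode Alice's function if $j$ is odd and Bob's if $j$ is even. Fix an integer $\Gamma>4dC|X|S/\sigma$ with $\Gamma=2^{O(d)}$, and choose $r=\Theta(\sqrt{\log n})$ with $\Gamma^r\le\sqrt n$. Consider
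\[
\mathcal E^*=\sum_{j=1}^r4\Gamma^{r-j}\mathcal E_j+\sum_{a\text{ odd}}u^r_{1,a}.
\]
In a minimizer, every $u^j$ encodes the $j$th pointer. Otherwise, take a wrong output with the smallest $j$, flip it, and optimize the private variables of its lookup. By Lemma~\ref{lem:lookup} this gains at least $2\sigma\Gamma^{r-j}$. It loses at most $4\Gamma^{r-j-1}\cdot2dC|X|S$ in the next level, or at most $1$ if $j=r$. The gain is larger, a contradiction. All coefficients in the first sum are even, so the parity of $\min\mathcal E^*$ is the answer.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Represent $\mathcal E^*$ as a cut function, with value $1$ meaning the source side. A term $\lambda\xi(1-\xi')$ with $\lambda\ge0$ is an arc from $\xi$ to $\xi'$ of capacity $\lambda$. The third sum in $\mathcal E$ already has this form. For the other quadratic terms, write $-\lambda\xi\xi'=\lambda\xi(1-\xi')-\lambda\xi$. Positive linear terms become arcs to $t$. Negative ones become arcs from $s$, up to an even additive constant. So the maximum flow value has the parity of $\min\mathcal E^*$.

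Each player builds the arcs of his or her own levels, using private copies of $s$, $t$ and the variables $u^j_{i,a}$. Alice also builds the last sum. The two copies of each such vertex are joined by a path of $\ell=\lceil n^\delta\rceil$ links, with capacity $n^2$ in both directions. Every other arc has capacity at most $\Gamma^r2^{O(d)}N<n^2$. The same bound holds for the cut that puts all variables on the source side, so no minimum cut separates two copies.

The network contains a link for every arc that can occur, with capacity zero if it is absent. It also links each player's copy of $s$ to all nodes of that player. There are $rdC+2=n^{o(1)}$ long paths and $n^{\gamma+o(1)}$ nodes, which we pad to $n$ with leaves. The diameter is $\Theta(\ell)$.

Suppose an algorithm computes the flow value in $T\le r\ell/10$ rounds. The players simulate it with public coins, and both keep the states of all inner path nodes. During a block of $\ell-1$ rounds, nothing newly sent by one player's nodes affects the other's. So each player can simulate his or her own nodes for a block. They then exchange the words that these nodes sent into the paths, and update the paths. Including the announcement of the answer, this uses $2\lceil T/(\ell-1)\rceil+1<r-1$ messages and $n^{\delta+o(1)}=o(N/r)$ bits, a contradiction. Hence $T=\Omega(r\ell)=\Omega(D\sqrt{\log n})$.
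\end{proof}

\end{document}
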